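\documentclass[11pt]{scrartcl}
\usepackage{amsmath,amsthm,amssymb,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lo}{\underline{P}}
\newcommand{\up}{\overline{P}}
\newcommand{\upE}{\overline{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bS}{\mathbf{S}}
\DeclareMathOperator{\Var}{Var}

\title{Infinite-Randomness Criticality of Heisenberg Chains with Random Bonds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the antiferromagnetic spin-$\frac12$ Heisenberg chain with
sufficiently strong bond disorder obeys the infinite-randomness scaling that
Fisher predicted from the Ma--Dasgupta--Hu decimation. Its susceptibility is
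asymptotic to $\sigma^2/(4T\ln^2T)$ at low temperature $T$. The logarithm of the
spectral gap of $L$ spins, divided by $\sqrt L$, has an explicit limit law with
the same constant $\sigma$. Typical ground-state correlations decay at least like
$e^{-\eta\sqrt r}$, while averaged ones decay no faster than $r^{-2}$.
The proof is a rigorous version of the strong-disorder renormalization group,
carried out for crossing probabilities in the loop representation. It uses no
free-fermion structure.
\end{abstract}

\section{Introduction and main results}

\subsection{Antiferromagnetic chains with random bonds}

A chain of $L$ quantum spins of size $S\in\{\frac12,1,\frac32,\dots\}$ has the
Hilbert space $(\mathbb C^N)^{\otimes L}$, where $N=2S+1$. Let
$\bS_x=(S^1_x,S^2_x,S^3_x)$ be the spin at site $x$, and let $P_{x,x+1}$ be the
projection onto the singlet of two neighbouring spins. We study
\begin{equation}\label{eq:H}
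H_L=-\sum_{x=1}^{L-1}J_x\,P_{x,x+1},\qquad J_x>0 .
\end{equation}
The case of main interest is $S=\frac12$. Then
$P_{x,x+1}=\frac14-\bS_x\cdot\bS_{x+1}$, so that \eqref{eq:H} is the Heisenberg
antiferromagnet $\sum_xJ_x\,\bS_x\cdot\bS_{x+1}$ up to a constant. Larger $S$
gives the biquadratic spin-one chain and its $SU(N)$ relatives.
\begin{description}
\item[Assumption:] $J_x=e^{-D\xi_x}$, where the $\xi_x\ge0$ are independent and
identically distributed (iid), with a bounded density and finite moments of all
orders.
\end{description}
The number $D>0$ is the strength of the disorder. Exponentially distributed
$\xi_x$ give the standard family with density $D^{-1}J^{1/D-1}$ on $(0,1]$.
The symbols $\PP$ and $\E$ refer to the disorder.

Correlations in disordered $XY$ chains can be controlled by mapping the spins to
free fermions and using one-particle localization. This was done by Klein and
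Perez \cite{KP} and, through bounds on pfaffians, by Sims and Warzel \cite{SW}.
Neither ingredient is available for \eqref{eq:H}. The fermions interact, and the
chain is expected to be critical however strong the disorder is.

The expectation comes from a renormalization argument. Ma, Dasgupta and Hu
\cite{MDH,DM} froze the most strongly coupled pair of spins into a singlet. In
second-order perturbation theory this replaces three consecutive couplings by
$J_1J_3/(2J_2)$, and the step is then repeated. Fisher \cite{F} solved the
recursion and found that it flows to infinite randomness: at energy $e^{-\Gamma}$
the unpaired spins are a distance of order $\Gamma^2$ apart. This is the
\emph{random singlet phase}; see \cite{IM} for a review and \cite{HM,SM} for the
$SU(N)$ and Potts versions. The question is whether the Hamiltonian really behaves
as the recursion says. For fixed $D$ the perturbative step fails at a positive
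density of places, and its errors could build up over infinitely many scales.

\subsection{Susceptibility and spectral gap}

Write $\langle\cdot\rangle_{L,\beta}$ for the thermal state of $H_L$ and
$\mathcal M_L=\sum_xS^3_x$. The susceptibility is
\[
\chi(\beta):=\lim_{L\to\infty}\frac{\beta}{L}\,
\E\,\langle\mathcal M_L^2\rangle_{L,\beta}.
\]
Our estimates apply to the upper and the lower limit alike.

\begin{theorem}[Susceptibility]\label{thm:chi}
There is a $D_0<\infty$, depending on $S$ and on the law of $\xi_x$, such that for
every $D\ge D_0$ there is a $\sigma\in(0,\infty)$ with
\begin{equation}
\chi(\beta)=(1+o(1))\,\frac{S(S+1)}{3}\,\frac{\sigma^2\beta}{(\ln\beta)^2}
\qquad(\beta\to\infty).
\end{equation}
Moreover, $\sigma^2=(1+O(D^{-1/2}))\Var(\ln J_x)$.
\end{theorem}

For even $L$ the ground state is unique. Let $\Delta_L$ be the distance from its
energy to the rest of the spectrum.

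\begin{theorem}[Activated scaling of the gap]\label{thm:gap}
Let $D\ge D_0$ and let $\sigma$ be as above. As $L\to\infty$ through the even
integers,
\begin{equation}\label{eq:gaplaw}
-\frac{\ln\Delta_L}{\sqrt L}\ \longrightarrow\
\sigma\max_{0\le x\le1}|\mathsf B_x|\qquad\text{in distribution,}
\end{equation}
where $\mathsf B$ is a standard Brownian motion.
\end{theorem}

We add three comments.
\begin{enumerate}
\item The disorder strength is fixed in both limits. Theorem~\ref{thm:chi} is the
law predicted in \cite{F}. Theorem~\ref{thm:gap} says that the dynamical exponent
is infinite and that the tunnelling exponent is $\frac12$. The limit law is the
one obtained by Fisher and Young \cite{FY} for the random transverse-field Ising
chain. It depends on $S$ and on the distribution of the couplings only through
$\sigma$.
\item The closest rigorous work concerns models that reduce to a one-particle
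problem or to a product of $2\times2$ matrices. For the $XX$ chain the analogue of
Theorem~\ref{thm:chi} is Dyson's singularity of the density of states
\cite{Dy,KV}. Predictions of the renormalization group were proved for diffusion
in a random environment by Cheliotis \cite{Ch}, and for the classical continuum
random-field Ising chain by Collin, Giacomin and Hu \cite{CGH}. Determinantal
formulas for layered Ising models are given in \cite{CHM}.
\item For interacting quantum chains, disorder is known to round first-order
transitions \cite{AGL}, and localization has been proved in non-critical regimes,
e.g.\ in \cite{CKP,EK}. Symmetry arguments for slow decay of correlations are
discussed in \cite{PSMW}. We know of no earlier proof of infinite-randomness
scaling for the Heisenberg chain.
\end{enumerate}

\subsection{Ground-state correlations}

In a random singlet phase, typical and averaged correlations are very different.

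\begin{theorem}[Typical and averaged correlations]\label{thm:corr}
Let $D\ge D_0$. Let $\langle\cdot\rangle$ be the ground state on an interval that
contains $[-5r,5r]$ and has an even number of sites. The following bounds are
uniform in the interval.
\begin{enumerate}
\item[(a)] For every $\delta>0$ there is an $\eta>0$ such that
$\PP\big(|\langle\bS_0\cdot\bS_r\rangle|\le e^{-\eta\sqrt r}\big)\ge1-\delta$ for
all large $r$.
\item[(b)] There is a $c>0$ such that, for all large $r$,
\[
\sum_{x=-4r}^{-r}\ \sum_{y=r}^{4r}\E\,|\langle\bS_x\cdot\bS_y\rangle|\ \ge\ c .
\]
\end{enumerate}
\end{theorem}

The sum in (b) has of order $r^2$ terms, so the mean correlation of these pairs is
at least of order $r^{-2}$. Both exponents are those of \cite{F}. We do not prove
the opposite inequalities. The three theorems are also expected to hold at weak
disorder, apart from the approximation of $\sigma$, and this remains open.

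All three follow from Theorem~\ref{thm:RG}, which describes the chain at every
energy scale by independent effective bonds. Its proof has two parts. First we
show that the decimation rule holds with errors that add up
(Theorem~\ref{thm:dec}). This alone cannot be iterated: after a change of scale by
a factor $M$, the errors have grown by $M^2$. We then redefine each new coupling
as a true crossing rate, and show that this rate is almost independent of the
boundary conditions (Theorem~\ref{thm:slope}). The accumulated error is thereby
absorbed into the coupling. Since the new coupling depends only on the bonds it
replaces, independence is preserved exactly.

\section{Effective bonds in the loop representation}

Multiplying $H_L$ by a constant does not affect our results, so we assume from now
on that $\xi_x\ge1$. Constants $C,c$ may depend on $S$ and on the law of $\xi_x$.
In Section~\ref{sec:final} they may also depend on $D$.

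\subsection{Loops and colours}

We recall the representation of Aizenman and Nachtergaele \cite{AN}; see also
\cite{ADW}. Draw a vertical time line, periodic with period $\beta$, over every
site. The region between the lines $x$ and $x+1$ is \emph{column} $x$. Place
horizontal \emph{rungs} in it according to a Poisson process of intensity $J_x/N$.
Loops are formed by following a time line, and crossing each rung that is met
while reversing direction. Let $P$ be the Poisson law weighted by
$N^{\#\text{loops}}$ and normalized.

After conjugation with a diagonal unitary, $e^{-tH_L}$ has non-negative entries in
the $S^3$-basis. The resulting space-time spin configuration is obtained from $P$
by giving $(-1)^xS^3_x$ an independent, uniformly distributed value on each loop.
In particular,
\begin{align}
\langle\bS_x\cdot\bS_y\rangle_{L,\beta}
&=(-1)^{x-y}S(S+1)\,P\big((x,0)\text{ and }(y,0)\text{ lie on one loop}\big),
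\label{eq:two}\\
\langle\mathcal M_L^2\rangle_{L,\beta}
&=\tfrac13S(S+1)\,E\big[\#\text{loops that wind around the time circle}\big].
\label{eq:wind}
\end{align}

Paint the odd columns black and the even columns white. Paint each rung, viewed as
a thin band, in the colour of the two neighbouring columns. A rung thus cuts its
own column and joins its neighbours. The loops are the boundaries between the
colours, and each colour forms a continuum random-cluster model with $q=N^2$.

We use the following standard properties, valid for every $q\ge1$; see
\cite[Chs.~3, 4]{G} and, for continuous time, \cite{AN,Bj}. Let $R$ be a rectangle
made of consecutive columns.
\begin{description}
\item[(P1)] Given the rungs outside $R$, the law inside is a random-cluster
measure with some boundary condition. All these measures satisfy the FKG
inequality. They lie stochastically between $\phi^\circ_R$ and $\phi^\bullet_R$,
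in which all white, respectively all black, boundary points are wired together.
The conditional intensity of rungs in column $x$ lies in $[J_x/q,J_x]$.
\item[(P2)] For $A\subset\partial R$, let $\phi^A_R$ be the measure in which the
white points of $A$, and no other white points, are wired together. Thus
$\phi_R^{\partial R}=\phi_R^\circ$ and $\phi_R^\emptyset=\phi_R^\bullet$. Let
$A'\subset A$. Under $\phi_R^A$, given the white clusters that meet
$A\setminus A'$, the remaining configuration is stochastically less white than
under $\phi_R^{A'}$.
\item[(P3)] Suppose a boundary condition differs from that of $\phi_R^\circ$ only
at the top and the bottom. Then its measure can be coupled with $\phi^\circ_R$ so
that the configurations agree outside those black clusters of the former that meet
the top or the bottom.
\end{description}
Paths and clusters in a rectangle never use the boundary wiring. For an event in a
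rectangle, $\lo$ and $\up$ denote the infimum and supremum of its probability over
all boundary conditions, and $\upE$ is the supremum of an expectation. By (P1),
$\lo$ is supermultiplicative and $\up,\upE$ are submultiplicative over disjoint
rectangles. By FKG, $\lo$ is also supermultiplicative for overlapping rectangles
if all events favour the same colour.

For an interval $K$ of columns, a \emph{$t$-crossing} of $K$ is a monochromatic
path from the left to the right side of $K\times[0,t]$. Either there is a white
$t$-crossing, or there is a black path from the bottom to the top. Every statement
below also holds with the colours exchanged.

\subsection{Effective bonds}

A \emph{stretch} is an interval of an odd number of columns. It has the colour of
its two end columns. Its length is $\ell$, and we put
$\lambda=\sum_x(1+|\ln J_x|)\ge\ell$, the sum being over its columns. The next
definition says that, at time resolution $e^\Gamma$, a stretch acts like a single
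column with coupling $e^{-\zeta}$.

\begin{definition}
Let $\zeta\ge\Gamma\ge1$, $s\ge0$ and $\tau=e^\Gamma$. A black stretch $K$ is a
\emph{$(\zeta,s)$-bond at scale $\Gamma$} if:
\begin{description}
\item[(E1)] $\tau^{-2}\int_0^\tau\!\int_0^\tau c(u,u')\,du\,du'\ge e^{-s}$. Here
$c(u,u')$ is the $\lo$-probability that a black path in $K\times[0,\tau]$ joins
the left side at time $u$ to the right side at time $u'$.
\item[(E2)] $\up(\text{white $t$-crossing of }K)\le t\,e^{-\zeta+s}$ for all
$t\ge\tau$.
\item[(E3)] $\lo(\text{white $\tau$-crossing of }K)\ge\tau\,e^{-\zeta-s}$.
\end{description}
We call $\zeta$ the \emph{height} and $s$ the \emph{error}.
\end{definition}

These conditions depend only on the sequence of couplings in $K$. By (E1) and
translation invariance in time, we also have:
\begin{description}
\item[(E4)] Any given point on either side of $K$ is joined to the other side, by
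a black path that stays within time $\tau$ of it, with $\lo$-probability at least
$e^{-s}$.
\end{description}

\begin{lemma}\label{lem:triv}
A single column with $J=e^{-\zeta}$ is a $(\zeta,1+\ln q)$-bond at every scale
$\Gamma\le\zeta$. Every stretch is a $(\zeta,\zeta+C\lambda)$-bond at scale
$\Gamma$, for every $\zeta\ge\Gamma$.
\end{lemma}
\begin{proof}
The first claim follows from the intensity bounds in (P1). In the second, (E2) is
trivial. In a unit time interval, with probability at least $e^{-C\lambda}$, all
columns of a prescribed colour have a rung and the others have none. This gives
(E3). It also gives (E1), since a fraction at least $1/\tau$ of the pairs $(u,u')$
has $|u-u'|\le1$.
\end{proof}

\subsection{Main result: renormalization}

A \emph{decomposition at scale $\Gamma$} is a random partition of all columns of
$\Z$ into effective bonds at scale $\Gamma$ that forms a stationary renewal
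process. That is, its joint law with the couplings is shift invariant and, seen
from an endpoint, the data of successive bonds (couplings, height, error) are iid.
It may use auxiliary randomness. We write $\zeta,s,\ell,\lambda$ for the data of
one bond, $\|\cdot\|_k$ for the norm in $L^k(\PP)$, and
$\mathcal Q(X,\delta)=\sup_y\PP(y\le X\le y+\delta)$. Put $p=10^6$.

\begin{theorem}[Flow to infinite randomness]\label{thm:RG}
There are constants $A$ and $D_0$ such that, for $D\ge D_0$ and all sufficiently
large $\Gamma$, there is a decomposition at scale $\Gamma$ with the following
properties.
\begin{description}
\item[(H1)] $\|\zeta\|_p\le A\Gamma$ and $\Var\zeta\ge\Gamma^2/A$.
\item[(H2)] $\zeta$ has no atoms, and
$\mathcal Q(\zeta,\Gamma^{1/2})\le\Gamma^{-1/4}$.
\item[(H3)] $\|s\|_{10}\le\Gamma^{1/4}$.
\item[(H4)] $\|\lambda\|_p\le\Gamma^{2.001}$.
\end{description}
As $\Gamma\to\infty$, the variable $\zeta/\Gamma-1$ converges in law to a standard
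exponential variable, and
\begin{equation}\label{eq:sigma}
\Gamma^{-2}\Var\zeta\to1,\qquad\Gamma^{-2}\,\E\ell\to\sigma^{-2},
\end{equation}
where $\sigma^2=(1+O(D^{-1/2}))\Var(\ln J_x)$.
\end{theorem}

The exponential law is Fisher's fixed point. Property (H3) says that the error is
negligible compared with the height.

\section{Bounds on Crossings of Composite Stretches}\label{sec:det}

In this section the couplings are fixed and $\Gamma$ is large. Let
$K=K_1\cdots K_n$ be a union of consecutive $(\zeta_i,s_i)$-bonds at scale
$\Gamma$. Their colours alternate. We assume that $K$ is \emph{admissible}:
\[
n\le\Gamma^{1/100},\qquad\max_i\zeta_i\le\Gamma^{3/2}.
\]
The \emph{profile} of $K$ is defined by $w_0=0$ and $w_i-w_{i-1}=\pm\zeta_i$, with
the plus sign if $K_i$ is black. For $i<j$ we call $w_j-w_i$ a \emph{rise} and
$w_i-w_j$ a \emph{drop}. We call $K$ a \emph{black slope} of height $w_n$ if
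$0\le w_i\le w_n$ for all $i$.

\subsection{Decimation}

Put $\kappa_i=3s_i+2\Gamma^{1/10}$ for $1\le i\le n$, $\kappa_0=\kappa_{n+1}=0$,
and
\[
\eps=6\sum_is_i+\Gamma^{1/5},\qquad
V_g=\max\sum_k\Big(w_{i_k}-w_{j_k}-g+\sum_{l=i_k}^{j_k+1}\kappa_l\Big).
\]
The maximum is over all families $i_1<j_1<i_2<j_2<\cdots$, including the empty
one. Note that $\eps-2\sum\kappa_i\ge\frac12\Gamma^{1/5}$. This margin will absorb
all terms of order $n^2$, $\ln\Gamma$ and $\Gamma^{1/10}$.

\begin{theorem}\label{thm:dec}
Let $g\ge\Gamma$.
\begin{enumerate}
\item[(a)] If $K_1$ and $K_n$ are white, then
$\lo(\text{black $C^ne^g$-crossing of }K)\ge C^{-n}e^{-V_g}$.
\item[(b)] If $K_1$ and $K_n$ are black and no drop exceeds $g$, then
\[
\up(\text{white $t$-crossing of }K)\le t\,e^{-w_n+\eps}\qquad(t\ge e^g).
\]
\item[(c)] Suppose no drop exceeds $g$, and $K$ either has white ends or is a
black slope. Then
$\up(\text{no black $e^{g+\eps}$-crossing of }K)\le e^{-\Gamma^3}$.
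\end{enumerate}
\end{theorem}

\begin{proof}
All three claims say that black is strong. We therefore run the decimation with
pessimistic heights for black, so that each error is paid for only at the start.
Put $\Lambda=\exp(\Gamma^{1/10})$.

A \emph{state at level $\gamma$} consists of disjoint subintervals of $K$, called
\emph{blocks}, and a time $t=\theta e^\gamma$. The first and last blocks are
attached to the ends of $K$, may be empty, and have height $\infty$. Every other
block has a finite height $a\ge\gamma$. Two consecutive blocks, together with
everything between them, form a \emph{link}, which has a height $d\ge\gamma$. For
blocks of finite height and for links we require
\begin{align}
\up(\text{white $t'$-crossing of the block})&\le t'e^{-a}/\Lambda
\qquad(t'\ge t),\label{eq:A}\\
\lo(\text{black $t$-crossing of the link})&\ge\tfrac12e^{\gamma-d}.\label{eq:B}
\end{align}
We will always have $1\le\theta\le C^n$. Hence each block of finite height has a
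black path from time $0$ to time $t$ with $\lo$-probability at least $\frac12$.
Such a path joins any black $t$-crossings of the two links containing the block.

\emph{The initial state.} Take $\gamma=\Gamma$ and $\theta=n$, with empty end
blocks. The other blocks are the black $K_i$ for which
$a:=\zeta_i-s_i-\ln\Lambda$ is at least $\Gamma$. Then \eqref{eq:A} is (E2). Give
each link the height
\begin{equation}\label{eq:d}
d=\Gamma+\sum_{i\ \text{white}}(\zeta_i-\Gamma)+\sum_i(s_i+2),
\end{equation}
where the sums run over the $K_i$ in the link.

To check \eqref{eq:B}, consider rectangles $K_i\times[u_i,u_i+\tau]$ whose offsets
$u_{i+1}-u_i$ are independent and uniform in $[-\tau,\tau]$. By (P1) we may give
these rectangles independent configurations with the laws $\phi^\circ$. Each white
$K_i$ has a black crossing with probability at least $e^{\Gamma-\zeta_i-s_i}$.
Select one such crossing in each. Relative to the adjacent black rectangles, their
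endpoints are independent and uniform in intervals of length $2\tau$ that contain
$[0,\tau]$. By (E1), each black $K_i$ joins its two endpoints with probability at
least $e^{-s_i}/4$. At an end of the link we use an auxiliary uniform point. Thus
\eqref{eq:B} holds on average over the offsets, and hence for some fixed choice of
them. The rectangles span a time of at most $n\tau$.

\emph{Raising the level.} If a $t$-crossing has $\lo$-probability at least $\pi$,
then stacking disjoint rectangles gives
\begin{equation}\label{eq:boost}
\lo(\text{$t'$-crossing})\ge\tfrac12\min\{1,\pi t'/(2t)\}\qquad(t'\ge t).
\end{equation}
So $\gamma$ can be raised to any value not exceeding the smallest height, provided
$\theta$ is multiplied by $4$.

\emph{Removing a block of height $\gamma$.} Its two links, of heights $d$ and
$d'$, become one link of height $d''=d+d'-\gamma$. By FKG this link is crossed
with probability at least $\frac18e^{\gamma-d''}$. Multiplying $\theta$ by $16$
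restores \eqref{eq:B}.

\emph{Removing a link of height $\gamma$.} The link becomes a block of height
$a''=a+a'-\gamma$, where $a$ and $a'$ are the heights of its two blocks. The
neighbouring links keep their heights but become longer. By FKG their crossing
probabilities lose at most a factor $4$, and we again multiply $\theta$ by $16$.

It remains to check \eqref{eq:A} when $a''<\infty$. Let $T=\lceil\Gamma^3\rceil$
and $v=Tt$. For $t'\ge v$, divide $[0,t']$ into at most $t'/v$ slabs of duration
between $v$ and $2v$. By \eqref{eq:B}, a slab lacks a black crossing of the new
block with probability at most $2^{-T}$. If no slab lacks one, a white crossing
stays in two adjacent slabs, where it crosses both old blocks. The probability of
a white crossing is therefore at most
\[
\frac{t'}{v}\Big(\frac{16v^2e^{-a-a'}}{\Lambda^2}+2^{-T}\Big)
\le\frac{t'e^{-a''}}{\Lambda},
\]
because $32T\theta\le\Lambda$ and $a''\le\Gamma^2$. For $t\le t'<v$ the product
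bound $t'^2e^{-a-a'}/\Lambda^2$ suffices.

We repeat these operations until we reach a prescribed level and all heights
exceed it. There are at most $n$ removals, so indeed $\theta\le C^n$.

\emph{Proof of (a).} The height of a link is at all times an alternating sum of
consecutive initial heights. If the bonds between its two blocks are
$K_{i+1},\dots,K_j$, then \eqref{eq:d} gives
\begin{equation}\label{eq:dbound}
d\le w_i-w_j+\sum_{l=i}^{j+1}\kappa_l .
\end{equation}
Here we used that a black bond which is not an initial block has
$\zeta_l<\Gamma+s_l+\ln\Lambda$. Stop at level $g$, and join the crossings of the
remaining links through the remaining blocks. FKG, \eqref{eq:B} and
\eqref{eq:dbound} give the claim. If no link remains, the last one removed was all
of $K$, and it is crossed with probability at least $\frac12$.

\emph{Proof of (b).} Give the first and last links the height $\infty$, for which
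\eqref{eq:B} is trivial. Stop at level $g'=g+\sum\kappa_l$. By \eqref{eq:dbound}
no link of finite height remains, so at most one block of finite height remains.

Let $a^*$ be the largest alternating sum $a-d+a'-\dots+a''$ over consecutive
finite blocks of the initial state; put $a^*=\Gamma$ if there are none. Taking the
sum from the first such block to the last shows that $a^*\ge w_n-\sum\kappa_l$.
If $a^*\le g'$, the claimed bound is at least one. Otherwise, note that removing a
smallest height does not change the largest alternating sum, as long as that sum
exceeds the level. Hence a block of height $a^*$ remains. Now use \eqref{eq:A} at
time $\max\{t,\theta e^{g'}\}\le t\,\theta e^{\sum\kappa_l}$.

\emph{Proof of (c).} For white ends, apply (a) with $g'$ in place of $g$. Then
$V_{g'}=0$, and it suffices to stack $\lceil C^n\Gamma^3\rceil$ rectangles.

A black slope is first \emph{padded}: we add one white column with coupling $J$ on
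each side. Under $\phi^\circ$, a rung in an added column only attaches a dead end
to a black cluster. These rungs therefore form independent Poisson processes of
intensity $J/q$, and the configuration in $K$ has its own law $\phi^\circ$. For
$J=e^{-\Gamma}$ the padded profile still has no drop exceeding $g$. The first case
now applies, by Lemma~\ref{lem:triv}; replacing $n$ by $n+2$ affects none of the
estimates.
\end{proof}

\subsection{Insensitivity to boundary conditions}

Let $2\Gamma\le\Gamma'\le\Gamma^{3/2}$ and $\tau'=e^{\Gamma'}$. From now on $K$ is
an admissible black slope of height $h\ge\Gamma'$, and all its drops are smaller
than $\Gamma'$. Put $\bar s=\max_is_i$ and $\mu=\Gamma^{1/2}$.

\begin{definition}
The slope $K$ is \emph{regular} if $n\ge5$, if $\bar s\le\Gamma^{1/3}$, and if
each $|w_j-w_i|$ with $i<j$ differs by at least $\mu$ from each of $0$, $\Gamma$
and $\Gamma'$.
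\end{definition}

\begin{theorem}\label{thm:slope}
At scale $\Gamma'$:
\begin{enumerate}
\item[(a)] $K$ is an $(h,\eps)$-bond.
\item[(b)] If $K$ is regular, it is a $(\zeta',10\bar s+\Gamma^{1/5})$-bond for
some $\zeta'$ with $|\zeta'-h|\le\eps$. The number $\zeta'$ is determined by
$\Gamma'$ and the couplings in $K$.
\end{enumerate}
\end{theorem}

The point of (b) is that the sum of the errors is replaced by their maximum.

\begin{proof}[Proof of (a), and of (E1) in (b)]
Condition (E2) is Theorem~\ref{thm:dec}(b). Choose $g$ with $C^ne^g=\tau'$. Any
$k\ge1$ disjoint rises add up to at most $h+(k-1)\Gamma'$. So, with the colours
exchanged, $V_g\le h-\Gamma'+2\sum\kappa_l+Cn^2$. Theorem~\ref{thm:dec}(a) then
gives (E3).

For (E1), pad $K$ with $J=1/\tau'$. Under $\phi^\circ$, the probability of a black
$\tau'$-crossing of the padded stretch is at most the expected number of connected
pairs of rungs, one in each added column. This is at most the left side of (E1).
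No drop of the padded profile exceeds $\Gamma'$, so $V_g\le2\sum\kappa_l+Cn^2$ for
that profile, and (E1) follows with error $\eps$.

If $K$ is regular, every drop of the padded profile is at most $\Gamma'-\mu$,
except for the two drops across a single added column. Only these two contribute
to $V_g$. Hence $V_g\le6\bar s+C\Gamma^{1/10}$, which gives (E1) with the error
claimed in (b).
\end{proof}

For the rest of the section $K$ is regular, so that $n\eps=o(\mu)$. We write
$X\lesssim Y$ for $X\le e^{Cn\eps}Y$. Events of probability at most
$e^{-\Gamma^3}$ are called \emph{negligible}. We may ignore them, since all our
sums have $e^{O(\Gamma^2)}$ terms and all our bounds are at least
$e^{-O(\Gamma^2)}$.

Divide $[0,\tau']$ into \emph{slots} of equal duration $u$, where
\[
4\,\Gamma^3e^{\Gamma+2\bar s}\le u\le8\,\Gamma^3e^{\Gamma+2\bar s}.
\]
A \emph{seam} across consecutive bonds is a curve from left to right that runs
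through each bond in that bond's own colour. By (E4), up to a negligible event,
every slot contains a seam across $K_1K_2$ and a seam across $K_{n-1}K_n$.

In a rectangle made of slots, let $Y$ be the number of slots that contain the left
endpoint of a white crossing. Let $Y_2$ be the number of pairs of such slots whose
indices differ by at least $3$. Define $Y'$ and $Y'_2$ in the same way on the
right. The next lemma shows that white crossings are unlikely to touch a side at
two separated times.

\begin{lemma}\label{lem:double}
In $R=K\times[0,\tau']$ we have
$\upE[Y_2Y'+YY'_2]\lesssim e^{\Gamma'-h-\mu}$.
\end{lemma}

\begin{proof}
Let $F=K_1\cdots K_i$ be an initial segment that is a black slope. Let $h_F$ be
its height and $g$ its largest drop, with $g=\Gamma$ if $i=1$. We claim that in
$F\times[0,t]$, for multiples $t\in[e^g,\tau']$ of $u$,
\begin{equation}\label{eq:Y}
\upE Y\lesssim te^{-h_F},\qquad
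\upE Y_2\lesssim te^{-h_F}\big(e^{-\mu}+te^{-h_F}\big).
\end{equation}
For $F=K_1$, a white crossing that starts in a slot is confined to that slot and
its two neighbours by their black crossings. So \eqref{eq:Y} follows from (E2) and
submultiplicativity.

Otherwise, removing the largest drop from $F$ leaves black slopes $F_1$ on the
left and $F_2$ on the right. Their drops are at most $g$. Their heights satisfy
$h_F=h_1+h_2-g$, and regularity gives $h_1,h_2\ge g+\mu$. Group the slots into
\emph{slabs} of duration $v\in[e^{g+\eps},e^{g+2\eps}]$; the last slab may be
shorter. By Theorem~\ref{thm:dec}(c), up to a negligible event, every white
crossing of $F$ stays in the slab where it starts and the two neighbouring slabs.
It crosses both $F_1$ and $F_2$ there. In a rectangle made of a bounded number of
slabs, induction and Theorem~\ref{thm:dec}(b) give
\begin{equation}\label{eq:local}
\upE Y(F_1)\,\up(F_2\text{ is crossed})\lesssim ve^{-h_F},\qquad
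\upE Y_2(F_1)\,\up(F_2\text{ is crossed})\lesssim ve^{-h_F-\mu}.
\end{equation}
Summing the first bound over the slabs estimates $\upE Y$. The second bound
controls the pairs in $Y_2$ whose triples of slabs overlap. All other pairs occupy
disjoint rectangles and contribute $\lesssim(te^{-h_F})^2$. Each of the at most
$n$ induction steps loses a factor $e^{C\eps}$, and only the bound on $\upE Y$ is
ever squared. This proves \eqref{eq:Y}. Its mirror image holds for final segments
of $K$.

Now split $K$ itself into $F_1$ and $F_2$. By the mirror image of \eqref{eq:Y},
the bounds \eqref{eq:local} hold with $\upE Y'(F_2)$ in place of
$\up(F_2\text{ is crossed})$. The product $Y_2Y'$ counts choices of three slots.
Group these slots according to the overlaps of their triples of slabs. After
summation over its position, every group contributes $\lesssim e^{\Gamma'-h}$, and
a group containing both left slots contributes $\lesssim e^{\Gamma'-h-\mu}$. The
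contributions of different groups multiply. Since $h\ge\Gamma'+\mu$, this proves
the bound for $Y_2Y'$. The term $YY'_2$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slope}(b)]
Let $\mathcal C$ be the event that $R$ has a white crossing, and put
$\pi=\phi^\circ_R(\mathcal C)$. Define $\zeta'$ by $\pi=\tau'e^{-\zeta'}$. Part
(a) gives $|\zeta'-h|\le\eps$, so $\zeta'\ge\Gamma'$. It also shows that any
quantity $\lesssim e^{\Gamma'-h-\mu}$ is at most $e^{-\mu/2}\pi$.

Take the slabs belonging to the largest drop of $K$. Their duration is
$v\lesssim\tau'e^{-\mu}$. For $t\ge\tau'$, a white $t$-crossing lasts at most
$3v$, except with probability $te^{-\Gamma^3}$. It then lies in one of at most
$2t/\tau'$ translates of $R$. Its probability is thus at most $3te^{-\zeta'}$,
which gives (E2). Condition (E3) will follow from
\begin{equation}\label{eq:insens}
\phi_R^\circ(\mathcal C)\le C\,\Gamma^6e^{10\bar s}\,\phi_R^\bullet(\mathcal C).
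\end{equation}

\emph{Step 1: only two windows of the boundary matter.} A \emph{window} consists
of three consecutive slots, at least two slots away from the top and the bottom.
Let $I$ and $I'$ be windows, viewed as subsets of the left and the right side. We
write $I\leftrightarrow I'$ if a white path in $R$ joins them.

A crossing cluster that comes within time $v$ of the top or bottom is confined to
a bounded number of slabs. This has probability
$\lesssim ve^{-h}\lesssim e^{\Gamma'-h-\mu}$. By Lemma~\ref{lem:double} the same
bound holds for the event $Y_2+Y'_2>0$. On the rest of $\mathcal C$, some white
cluster meets two windows $I,I'$ and no other part of $\partial R$. Property (P2),
with $A=\partial R$ and $A'=I\cup I'$, therefore gives
\begin{equation}\label{eq:s1}
\tfrac12\pi\le\sum_{I,I'}\phi_R^{I\cup I'}(I\leftrightarrow I').
\end{equation}

\emph{Step 2: removing the two ends.} Let $Q$ be the rectangle in $K_1$ obtained
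by adding one slot above and below $I$. Let $\hat I$ be $I$ with two slots added
above and below. Define $Q'$ and $\hat I'$ likewise on the right. Let $G$ be the
event that some connected white set in $R\setminus(Q\cup Q')$ contains a crossing
of $K_2\times\hat I$ and a crossing of $K_{n-1}\times\hat I'$. This event favours
white and depends only on the rungs outside $Q\cup Q'$.

Suppose that $I\leftrightarrow I'$ and that every slot has its seams. The black
parts of the seams force the path to cross $Q$ and $Q'$. Consider a part of the
path that runs from $Q$ to $Q'$ outside both. It starts between the seams in the
two outermost slots of $\hat I$. To leave the region between them, it must either
meet the white part of one of these seams or cross $K_2\times\hat I$ itself. The
same holds on the right, so $G$ occurs. Conditioning on the outside of $Q\cup Q'$
and using (E2), we obtain, up to a negligible term,
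\begin{equation}\label{eq:s2}
\phi_R^{I\cup I'}(I\leftrightarrow I')
\le25u^2e^{-\zeta_1-\zeta_n+2\bar s}\,\phi_R^{I\cup I'}(G).
\end{equation}

\emph{Step 3: closing the windows.} Recall that $\zeta_i\ge\Gamma+\mu$ for all
$i$. Given the outside of $Q\cup Q'$, the following has probability at least
$\frac12$: neither $Q$ nor $Q'$ has a white crossing, and both have black
crossings in their outermost slots. On this event the white clusters of $I\cup I'$
stay inside $Q\cup Q'$. By (P2) with $A'=\emptyset$,
\begin{equation}\label{eq:s3}
\phi_R^{I\cup I'}(G)\le2\,\phi_R^\bullet(G).
\end{equation}

\emph{Step 4: restoring the ends.} By (E3) and (E4), $K_1K_2\times\hat I$ has a
white crossing with $\lo$-probability at least $e^{\Gamma-\zeta_1-2\bar s}$. By
(E2), $K_2\times\hat I$ has a white path from bottom to top with $\lo$-probability
at least $\frac12$. These two events, their counterparts on the right, and $G$
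together imply $\hat I\leftrightarrow\hat I'$. By FKG,
\begin{equation}\label{eq:s4}
\phi_R^\bullet(\hat I\leftrightarrow\hat I')
\ge\tfrac14e^{2\Gamma-\zeta_1-\zeta_n-4\bar s}\,\phi_R^\bullet(G).
\end{equation}

At most $49YY'$ pairs of windows satisfy $\hat I\leftrightarrow\hat I'$. Combining
\eqref{eq:s1}--\eqref{eq:s4} thus yields
$\pi\le C\Gamma^6e^{10\bar s}\phi_R^\bullet[YY']$. Since $Y\le3+Y_2$ and
$Y'\le3+Y'_2$, we have
\[
YY'\le9\cdot\mathbf 1_{\mathcal C}+3YY'_2+Y_2Y'.
\]
By Lemma~\ref{lem:double}, the last two terms have expectation at most
$3e^{-\mu/2}\pi$. As $\bar s\le\Gamma^{1/3}$, they can be absorbed in the left
side. This proves \eqref{eq:insens}.
\end{proof}

\section{Proof of the flow to infinite randomness}

Put $\alpha=10^{-4}$. Suppose we have a decomposition that satisfies (H1)--(H4) at
a scale $\Gamma$ which is large in terms of $A$ and $q$. We construct one at any
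scale
\[
\Gamma'=M\Gamma,\qquad\Gamma^\alpha\le M\le\Gamma^{3\alpha}.
\]
The new stretches are the slopes between successive $\Gamma'$-extrema of the
profile. For Brownian motion this decomposition is due to Neveu and Pitman
\cite{NP}. Its relation to decimation is explained in \cite{LMF,Ch}.

\subsection{The law of a slope}

Let $(w_i)_{i\in\Z}$ be the profile of the given decomposition. Call $i$ a
\emph{$\Gamma'$-extremum} if the partial sums of both
$\zeta_{i+1}-\zeta_{i+2}+\cdots$ and $\zeta_i-\zeta_{i-1}+\cdots$ reach $\Gamma'$
before they become negative. Each of these two escape events has the same
probability $\varpi>0$. The extrema are alternately minima and maxima.

Let $\mathcal S_m$ be the event that $m$ given consecutive bonds form a slope of
height at least $\Gamma'$, in which all drops (for a white slope, all rises) are
smaller than $\Gamma'$. Indices $i_0<\dots<i_k$ are consecutive extrema exactly
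when each group of bonds between them satisfies its event $\mathcal S_m$, and the
two outward escape events hold at $i_0$ and $i_k$. All these events concern
different bonds, and the last two contribute the factor $\varpi^2$, which is the
density of extrema. Hence the slopes form a renewal process. If $n$ is the number
of bonds in one slope, then
\begin{equation}\label{eq:law}
\E\big[f(\text{slope});\,n=m\big]=\E\big[f(K_1,\dots,K_m);\,\mathcal S_m\big],
\end{equation}
with iid bonds on the right. The law of large numbers gives
\begin{equation}\label{eq:wald}
\E\sum_{i\le n}f(K_i)=\E n\cdot\E f .
\end{equation}

Let $v=\Var\zeta$. By (H1) and the central limit theorem, the profile falls by
more than $\Gamma'$ over $2\lceil\Gamma'^2/v\rceil$ given steps with probability
at least $\frac15$. Consequently, even after conditioning on any two of the bonds,
\begin{equation}\label{eq:tail}
\PP(\mathcal S_m)\le Ce^{-cm/M^2}.
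\end{equation}

\begin{lemma}\label{lem:h}
Let $h$ be the height of a slope. Uniformly under (H1) and (H2), as
$\Gamma\to\infty$:
\begin{enumerate}
\item[(a)] $h/\Gamma'-1$ converges in law to a standard exponential variable, and
eventually $\|h\|_p\le A_0\Gamma'$ with an absolute constant $A_0$;
\item[(b)] $\Var h=\E n\cdot\Var\zeta$, and $\E n\le CM^2$;
\item[(c)] $\mathcal Q(h,\Gamma^{1/2})\le CM^{-0.9}\,\Gamma^{-1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Follow a black slope up to the first time it reaches $\Gamma'$. The overshoot
is at most $\max_{i\le n}\zeta_i$. By \eqref{eq:wald} and \eqref{eq:tail} its
$p$-th moment is at most $CM^4\Gamma^p=o(\Gamma'^p)$. The steps after this
stopping time are again iid. The remaining gain $X$ is the maximum of this new
walk before the time $\nu$ at which it first has a drop of $\Gamma'$.

By Donsker's theorem, $X/\Gamma'$ converges in law to the maximum of Brownian
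motion before its first drop of size one. That variable is standard exponential
\cite{NP}. The argument for \eqref{eq:tail} shows that $\nu v/\Gamma'^2$ has
exponential tails with absolute constants. At even times the walk is a martingale,
so the Burkholder--Rosenthal inequality \cite{Bu} gives
\[
\E X^p\le C_p\big(\E(\nu v)^{p/2}+\E\nu\,\E\zeta^p\big)
\le C_p'\,\Gamma'^p+CM^2\Gamma^p .
\]
Here $C_p$ and $C'_p$ are absolute. This proves (a), and also
$\Var h/\Gamma'^2\to1$.

(b) The value of the profile at the $k$-th extremum, divided by $\sqrt k$, is
asymptotically normal. Its limiting variance is $\Var h$ if we sum over slopes,
and $\E n\cdot\Var\zeta$ if we sum over bonds. The bound on $\E n$ follows from
(a) and (H1).

(c) We use \eqref{eq:law}. Since $\|w_m\|_p\le C\sqrt m\,\Gamma$, the terms with
$m\le M^{1.8}$ contribute at most $CM^{2-p/10}\le\Gamma^{-1}$.

For larger $m$, split the bonds into three groups of nearly equal size. On
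$\mathcal S_m$ the profile stays above $w_0$ in the first group and below $w_m$ in
the last. For a symmetric random walk without atoms, each of these events has
probability at most $Cm^{-1/2}$, by the theorem of Sparre Andersen. To the upward
steps in the middle group we apply Kesten's inequality \cite{Ke}: for iid
variables,
\[
\mathcal Q(X_1+\dots+X_k,\delta)
\le\frac{C\,\mathcal Q(X_1,\delta)}{\sqrt{k\,(1-\mathcal Q(X_1,\delta))}} .
\]
By (H2), the $m$-th term is at most $Cm^{-3/2}\Gamma^{-1/4}$. Summing over
$m>M^{1.8}$ proves (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:RG}}

We make each slope an effective bond at scale $\Gamma'$ as follows.
\begin{enumerate}
\item If $n>M^3$ or some $\zeta_i>\Gamma^{3/2}$, we call the slope \emph{wild} and
use Lemma~\ref{lem:triv} with height $h$.
\item Otherwise the slope is admissible. If it is regular, we use
Theorem~\ref{thm:slope}(b).
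\item In the remaining case we call it \emph{irregular} and use
Theorem~\ref{thm:slope}(a).
\end{enumerate}
Finally we add to each height an independent uniform variable in $[0,1]$, and we
add $1$ to each error. This removes atoms. The new data $(\zeta',s')$ depend only
on the slope, and not on its colour. We have thus obtained a decomposition at
scale $\Gamma'$. In all cases
\begin{equation}\label{eq:shift}
|\zeta'-h|\le\Gamma^{1/2}.
\end{equation}

\emph{(H1) and (H2).} If $A\ge A_0+2$, then (H1) follows from Lemma~\ref{lem:h}(a)
and \eqref{eq:shift}. By Lemma~\ref{lem:h}(c),
\[
\mathcal Q(\zeta',\Gamma'^{1/2})\le(\sqrt M+3)\,\mathcal Q(h,\Gamma^{1/2})
\le CM^{-0.4}\,\Gamma^{-1/4}\le\Gamma'^{-1/4}.
\]

\emph{(H4).} Since $\lambda'=\sum_i\lambda_i$, formulas \eqref{eq:law} and
\eqref{eq:tail} give
\[
\E\lambda'^p\le C\sum_mm^pe^{-cm/M^2}\,\E\lambda^p\le CM^{2p+2}\,\E\lambda^p .
\]
Hence $\|\lambda'\|_p\le M^{2.001}\|\lambda\|_p$.

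\emph{(H3).} Let $s_{(2)}$ be the second largest error in the slope, or zero if
$n=1$. Then $\sum s_i\le\bar s+ns_{(2)}$, and so
\begin{equation}\label{eq:snew}
s'\le10\bar s+2\Gamma^{1/5}+6ns_{(2)}\mathbf 1_{\rm irregular}
+(h+C\lambda')\mathbf 1_{\rm wild}.
\end{equation}
By \eqref{eq:wald},
$\|\bar s\|_{10}\le(\E n)^{1/10}\|s\|_{10}\le CM^{1/5}\Gamma^{1/4}$.

A slope is wild with probability at most $CM^2(e^{-cM}+\Gamma^{-p/2})$. By
H\"older's inequality, the last term of \eqref{eq:snew} has $L^{10}$-norm at most
one.

Next we bound the probability of an irregular slope. For iid bonds, (H2) shows
that a given $|w_j-w_i|$ lies within $\mu$ of $0$, $\Gamma$ or $\Gamma'$ with
probability at most $C\Gamma^{-1/4}$. In \eqref{eq:law} we sum this over
$i<j\le m\le M^3$. Furthermore, $\PP(n<5)\le CM^{-p}$ and
$\PP(\bar s>\Gamma^{1/3})\le CM^2\Gamma^{-5/6}$. Altogether,
\[
\PP(\text{irregular})\le CM^9\Gamma^{-1/4}.
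\]
Since $s_{(2)}^{20}\le\sum_{i<j}s_i^{10}s_j^{10}$, we also obtain from
\eqref{eq:law} and \eqref{eq:tail} that
\[
\E(ns_{(2)})^{20}\le C\sum_mm^{22}e^{-cm/M^2}\|s\|_{10}^{20}
\le CM^{46}\|s\|_{10}^{20}.
\]
By the Cauchy--Schwarz inequality, the third term of \eqref{eq:snew} has
$L^{10}$-norm at most $CM^3\Gamma^{-1/80}\|s\|_{10}\le\Gamma^{1/4}$. Therefore
$\|s'\|_{10}\le CM^{1/5}\Gamma^{1/4}\le\Gamma'^{1/4}$.

\emph{The induction.} At scale $\Gamma_0=D$ we take single columns, with
$\zeta=D\xi_x$ and $s=1+\ln q$. Choose $A\ge A_0+2$ so that (H1) holds; this
choice does not depend on $D$. For large $D$, (H2)--(H4) hold as well. We iterate
along $\Gamma_{k+1}=\Gamma_k^{1+\alpha}$. Every large scale is reached from some
$\Gamma_k$ by one further step. Lemma~\ref{lem:h}(a) and \eqref{eq:shift} give the
limit law of $\zeta/\Gamma$ and the limit of its variance.

Put $\sigma_\Gamma^2=\Var\zeta/\E\ell$. By \eqref{eq:wald} and
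Lemma~\ref{lem:h}(b), $\Var h/\E\ell'=\sigma_\Gamma^2$. Thus \eqref{eq:shift}
implies $|\sigma_{\Gamma'}/\sigma_\Gamma-1|\le\Gamma^{-1/2}$. These bounds are
summable along the sequence $\Gamma_k$, and $\sigma_{\Gamma_0}^2=\Var(\ln J_x)$.
So $\sigma_\Gamma$ converges to a limit $\sigma$ of the stated size, which proves
\eqref{eq:sigma}. \qed

\section{Proof of the scaling laws}\label{sec:final}

A \emph{ring} is a monochromatic closed path that winds around the time circle.
Divide the circle into four quarters. An interval of columns contains a black ring
if every quarter has a black crossing and no union of two adjacent quarters has a
white crossing. Loops do not cross monochromatic paths.

\subsection{Proof of Theorem~\ref{thm:chi}}

By \eqref{eq:wind} we must show that the mean number of winding loops per site is
asymptotic to $\sigma^2/(\ln\beta)^2$. Fix a small $\eta>0$, define $\Gamma$ by
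$\beta=e^{(1+\eta)\Gamma}$, and take the decomposition of Theorem~\ref{thm:RG}.

Call a bond \emph{tall} if $\zeta\ge(1+2\eta)\Gamma$. This has probability
$e^{-2\eta}+o(1)$. By (H3), $\PP(s>\Gamma^{0.9})\le\Gamma^{-6.5}$. By (E2) and
(E4), a tall bond with $s\le\Gamma^{0.9}$ contains a ring of its own colour,
except with probability $e^{-\eta\Gamma/2}$. We select one ring in each tall bond
that has one.

The rings of two adjacent bonds have opposite colours, so a winding loop separates
them. The mean number of winding loops per site is therefore at least
$(e^{-4\eta}-o(1))/\E\ell$.

For the upper bound, let a \emph{cell} consist of a tall bond and all following
bonds before the next tall one. The number $m$ of bonds in a cell is geometric,
with bounded mean. Call the cell \emph{good} if its tall bond and the next tall
bond both have rings, and there is a seam across these two bonds and all bonds
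between them. The seam changes colour $m$ times. Every winding loop between the
two rings meets it, so there are at most $m$ such loops.

Suppose $m\le\Gamma^{0.05}$ and all errors involved are at most $\Gamma^{0.9}$.
Applying (E4) from left to right produces a seam in a time $2(m+1)e^\Gamma$ with
probability at least $\exp(-\Gamma^{0.96})$. The time circle allows more than
$e^{\eta\Gamma}/\Gamma$ attempts. Hence a cell fails to be good with probability
at most $C\Gamma^{-6}$, jointly in the disorder and the rungs.

Every winding loop visits some site at time zero. If the cell of that site and the
preceding cell are good, the loop has been counted above. The other winding loops
are at most as numerous as the sites in cells that are not good or follow a cell
that is not good. By (H4) and the Cauchy--Schwarz inequality, their mean number
per cell is at most $C\Gamma^{2.001}\Gamma^{-3}=o(1)$. The ends of the chain do
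not contribute as $L\to\infty$. The mean number of winding loops per site is thus
at most $(1+o(1))/\E\ell$.

By \eqref{eq:sigma}, $1/\E\ell=(1+o(1))(1+\eta)^2\sigma^2/(\ln\beta)^2$. Letting
$\eta\to0$ completes the proof. \qed

\subsection{Proof of Theorems~\ref{thm:gap} and \ref{thm:corr}}

We first relate the gap to crossings. For even $L$, the end columns of the chain
are black and its exterior is white.

\begin{lemma}\label{lem:gap}
Let $L$ be even. There is an absolute constant $\delta_0>0$ with the following
properties.
\begin{enumerate}
\item[(a)] Suppose the chain has a white $\frac t2$-crossing with probability at
least $1-\delta_0$, under every boundary condition at the top and the bottom. Then
the ground state is unique and $\Delta_L\ge1/t$.
\item[(b)] Suppose that at inverse temperature $\beta$ there is a black ring with
probability at least $\frac12$. Then $\Delta_L\le CL/\beta$.
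\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $\beta=2t$, and divide the cylinder into two rectangles centred at the
times $0$ and $t$. With probability at least $1-4\delta_0$, all four quarters have
white crossings. Then the loops through time $0$ stay in the first rectangle, and
those through time $t$ stay in the second. By (P3), conditionally on the second
rectangle, the loops through time $0$ are within $2\delta_0$ of a fixed law in
total variation.

Hence the joint law of the spin configurations $a,b$ at the two times is within
$C\delta_0$ of a product law in $\ell^1$. This joint law is $\varrho(a,b)^2$,
where $\varrho$ is the non-negative matrix $e^{-tH_L}$ normalized in
Hilbert--Schmidt norm. Since $(\sqrt x-\sqrt y)^2\le|x-y|$, the matrix $\varrho$
lies within $\sqrt{C\delta_0}$ of a matrix of rank one and norm one. For small
$\delta_0$, the ratio of its second eigenvalue to its first is therefore at most
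$e^{-1}$.

(b) The hypothesis of (a) always holds for large $t$. So the ground state is
unique, and it is a singlet by rotation invariance. It follows that
$\langle\mathcal M_L^2\rangle_{L,\beta}\le(SL)^2N^Le^{-\beta\Delta_L}$. A black
ring forces a winding loop, so by \eqref{eq:wind} the left side is at least
$\frac18$.
\end{proof}

Given a large length $L$, define $\Gamma$ by $L=\Gamma^{2.005}$. Let $W$ be the
profile of the decomposition at scale $\Gamma$, viewed as a function of position,
linearly interpolated and normalized by $W(0)=0$.

An interval of length $L$ contains about $\sigma^2\Gamma^{0.005}$ bonds. Their
lengths obey the law of large numbers, because
$\E\ell^2/(\E\ell)^2\le C\Gamma^{0.002}$. The bond covering a given point is
size-biased. By the Cauchy--Schwarz inequality, this turns a probability $\pi$
into at most $C\Gamma^{0.001}\sqrt\pi$. So (H1), (H3) and (H4) show that, with
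probability tending to one, the bonds meeting $[-5L,5L]$ form an admissible
sequence with
\begin{equation}\label{eq:small}
\max_i\zeta_i\le\Gamma^{1.001}=o(\sqrt L),\qquad\max_i\ell_i=o(L),\qquad
\eps\le\Gamma^{1/2}.
\end{equation}
Donsker's theorem for triangular arrays, with (H1) and \eqref{eq:sigma}, now gives
\begin{equation}\label{eq:BM}
\big(W(Lx)/\sqrt L\big)_{|x|\le5}\ \longrightarrow\
(\sigma\mathsf B_x)_{|x|\le5}\qquad\text{in law,}
\end{equation}
where $\mathsf B$ is a two-sided Brownian motion. Below we work on the event
\eqref{eq:small}.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\mathcal R_L$ be the largest rise of $W$ on $[0,L]$. By \eqref{eq:BM},
$\mathcal R_L/\sqrt L$ converges in law to
$\sigma\max_{0\le x\le y\le1}(\mathsf B_y-\mathsf B_x)$. By L\'evy's identity this
is the law in \eqref{eq:gaplaw}. It remains to show that
$-\ln\Delta_L=\mathcal R_L+o(\sqrt L)$ in probability.

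Cover the columns $0,\dots,L$ by a minimal union of bonds with black ends. Its
rises are at most $\mathcal R_L+o(\sqrt L)$. Apply Theorem~\ref{thm:dec}(c) with
the colours exchanged. It gives a white crossing in a time
$\exp(\mathcal R_L+o(\sqrt L))$ with probability at least $1-e^{-\Gamma^3}$, even
under $\phi^\bullet$. Now condition on the absence of rungs in the white columns
$0$ and $L$. This favours white, and it leaves the measure of the chain with black
wiring at the top and the bottom. So Lemma~\ref{lem:gap}(a) applies, and
$-\ln\Delta_L\le\mathcal R_L+o(\sqrt L)$.

Conversely, the chain contains a black slope of height
$h=\mathcal R_L-o(\sqrt L)$. If its largest drop $g$ exceeds $h-3\Gamma^{1/2}$,
replace the slope by its part to the left of that drop. This is a black slope of
height at least $g$. After at most $\Gamma^{1/100}$ replacements we have a slope
with $h=\mathcal R_L-o(\sqrt L)$ and $g\le h-3\Gamma^{1/2}$. By \eqref{eq:small},
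with probability tending to one it is not a single bond. For
$\beta=\exp(h-\frac32\Gamma^{1/2})$, Theorem~\ref{thm:dec}(b) and (c) give a black
ring with probability tending to one. Lemma~\ref{lem:gap}(b) yields
$-\ln\Delta_L\ge\mathcal R_L-o(\sqrt L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
We use \eqref{eq:small} and \eqref{eq:BM} with $L=r$. All crossing estimates are
uniform in the boundary conditions. They therefore hold for every chain under
consideration and every large $\beta$, and we may let $\beta\to\infty$ in
\eqref{eq:two}.

(a) Consider the event that the largest rises of $\mathsf B$ on $[-2^{-k},0]$ and
on $[0,2^{-k}]$ both exceed its largest drop on $[-2^{-k},2^{-k}]$. Its
probability is positive and independent of $k$. By Blumenthal's zero--one law, it
almost surely occurs for some $k\ge1$.

Thus, for small $\eta$ and large $r$, the following holds with probability at
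least $1-\delta$. There are a number $g\ge\Gamma$ and a union of bonds with white
ends inside $(-r,r)$, whose drops are at most $g$. This union contains, on each
side of the origin, a black slope of height at least $g+3\eta\sqrt r$.

Put $t=e^{g+\eta\sqrt r}$. By Theorem~\ref{thm:dec}(b), both slopes have black
paths from time $-2t$ to time $2t$. By Theorem~\ref{thm:dec}(c), the union has
black crossings during $[-2t,-t]$ and during $[t,2t]$. The probability that one of
these four paths is missing is $o(e^{-\eta\sqrt r})$. Together they contain a
black circuit that separates $(0,0)$ from $(r,0)$. The claim follows from
\eqref{eq:two}.

(b) Let $f$ be the continuous function with $f(0)=0$, derivative $-\frac12$ on
$[-2,2]$ and derivative $\frac52$ elsewhere. By \eqref{eq:BM}, the event that
$|W(rx)/\sqrt r-f(x)|\le0.01$ for all $|x|\le5$ has probability at least $c$.

On this event we build two circuits as in (a). All drops are at most
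$2.1\sqrt r$, while each of the intervals $[-4r,-2r]$ and $[2r,4r]$ contains a
rise of $4.9\sqrt r$. Taking $t=e^{3\sqrt r}$ gives a black circuit whose vertical
parts lie in these two intervals. On the bonds meeting $[-2r,2r]$ and their
neighbours, all rises are at most $0.1\sqrt r$, while each of $[-2r,-r]$ and
$[r,2r]$ contains a drop of $0.4\sqrt r$. Taking $t=e^{\sqrt r/4}$ gives a white
circuit that surrounds $[-r,r]\times\{0\}$ and lies inside the black one.

Both circuits exist with probability at least $\frac12$, and then some loop
separates them. At time zero this loop visits a site in $[-4r,-r]$ and a site in
$[r,4r]$. Summing \eqref{eq:two} over these pairs of sites proves the claim.
\end{proof}

\end{document}
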